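\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\title[Ground states and the Coleman--De Luccia conjecture]{Ground states of the Einstein--scalar field equations and the Coleman--De Luccia conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theory of vacuum decay in de Sitter space rests on the assumption, made by Coleman and De Luccia in 1980, that non-vacuum solutions of least action of the Euclidean Einstein--scalar field equations are $\mathrm O(4)$-symmetric. We study this problem for positive double well potentials, with no restriction on the metric or the topology. We construct a symmetric solution which bounds the range and the gradient of every non-constant solution. We prove that it is the unique minimizer of the action when the potential satisfies an explicit concavity condition, which we verify for the quartic potential in a range that includes gravitational effects of order one. We also prove the conjecture for double wells of arbitrary shape when Newton's constant is small at fixed Hubble radius, and in the thin-wall model for every tension and all nonnegative vacuum energies.
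\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian $4$-manifold and let $\phi:M\to\R$ be smooth. This paper concerns the system
\begin{equation}\label{ES}
\begin{cases}
\Ric=d\phi\otimes d\phi+V(\phi)\,g,\\
\Delta\phi=V'(\phi),
\end{cases}
\end{equation}
where $V$ is a positive potential with two wells. The manifold, the metric and the function are all unknown. In units where $8\pi G=1$, these are the Euler--Lagrange equations of the \emph{Euclidean action}
\[
S=\int_M\Big(-\frac R2+\frac{|\nabla\phi|^2}{2}+V(\phi)\Big).
\]
A solution is a \emph{vacuum} if $\phi$ is constant and equal to a local minimum of $V$. Adapting the terminology of \cite{CGGM}, we call a solution a \emph{ground state} if it has least action among non-vacuum solutions. We identify isometric solutions.

Two kinds of symmetric solution compete for this role. The \emph{Hawking--Moss solution} \cite{HM} is a round sphere with $\phi$ constant at the top of the barrier. A \emph{bounce} \cite{CDL} is a solution on $S^4$ of the form
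\begin{equation}\label{warped}
g=dr^2+\rho(r)^2g_{S^3},\qquad \phi=U(r),\qquad r\in[0,L],
\end{equation}
with $\dot U>0$ on $(0,L)$. The \emph{Coleman--De Luccia conjecture} asserts that
\begin{center}
\emph{ground states are $\mathrm O(4)$-symmetric.}
\end{center}

The action is unbounded above and below, and its critical points have infinite Morse index. Moreover, there is no ambient symmetry group with respect to which one could rearrange or reflect. We therefore compare solutions with each other directly. Every solution has $S=-\int_MV(\phi)$, so we need an upper bound for a weighted volume, as in Bishop's theorem. We obtain it in two steps. Gursky's inequality from conformal geometry gives
\[
\int_M\Big(V-\frac{|\nabla\phi|^2}{2}\Big)\big(V+|\nabla\phi|^2\big)\le24\pi^2,
\]
with equality for every bounce, because bounces are conformally round. We then bound the ratio of this integral to $\int_M V$ from below by means of a sharp gradient estimate.

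\medskip

Without gravity, the symmetry of least action solutions in $\R^N$ was proved by Coleman, Glaser and Martin \cite{CGM}. Caju, Gaspar, Guaraco and Matthiesen \cite{CGGM} proved it on a fixed round sphere, using a mountain pass characterization and polarization. Their theorem describes de Sitter space when the effect of $\phi$ on the metric is neglected, and it is our starting point. For the coupled system, symmetry has remained an assumption since \cite{CDL}; see \cite[\S4.4]{MRS}. The evidence for it includes the study of $\mathrm O(3)\times\mathrm O(2)$-symmetric solutions by Masoumi and Weinberg \cite{MW} and a holographic argument in anti-de Sitter space \cite{OSY}. We know of no earlier proof that a bounce minimizes the action among all non-vacuum solutions of \eqref{ES}, for any potential.

Several of our tools have a long history. Shooting for bounces is standard in the physics literature \cite{JS,HW}. Gradient comparison with a one-dimensional model goes back to Modica \cite{Modica} and Kr\"oger \cite{Kroger}; see also \cite{AX}. In those works the curvature bound is given in advance, while here it depends on the gradient being estimated. Along a bounce, the function $V-|\nabla\phi|^2/2$ is the tunneling potential of Espinosa \cite{Espinosa}. Identity \eqref{positivity} and the Lagrangian of Section \ref{sec:weak} are closely related to his formula for the action.

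\section{Main Results}

Our standing hypothesis is:
\begin{enumerate}
\item[(A)] \emph{$V:\R\to(0,\infty)$ is smooth and has exactly three critical points $\phi_-<\phi_0<\phi_+$. They are non-degenerate, and $\phi_\pm$ are local minima.}
\end{enumerate}
It is convenient to measure the action of a solution by its \emph{level}
\[
v=\frac{24\pi^2}{\int_MV(\phi)},\qquad\text{so that}\qquad S=-\frac{24\pi^2}{v}.
\]
Ground states are the non-vacuum solutions of least level. By Bishop's theorem, a solution with $\phi\equiv\phi_0$ has level at least $V(\phi_0)$, with equality only for the Hawking--Moss solution. We call a solution \emph{non-constant} if $\phi$ is non-constant.

Our first result holds for every double well.

\begin{theorem}\label{thm:gradient}
Assume (A), and suppose that \eqref{ES} has a non-constant solution. Then there is a bounce $(\rho,U)$ such that every non-constant solution satisfies
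\begin{equation}\label{grad}
U(0)\le\phi\le U(L),\qquad |\nabla\phi|\le\dot U\big(U^{-1}(\phi)\big).
\end{equation}
If one of these inequalities is an equality at some point, then the solution is this bounce.
\end{theorem}

We call it the \emph{principal bounce} and denote its level by $v_*$. In particular, if the ordinary differential equations admit no bounce, then the Hawking--Moss solution is the unique ground state.

For $v>0$, consider the condition
\begin{equation}\tag{C$_v$}
\Big(\frac32V-v\Big)V'^2+V(v-V)V''\ge0\qquad\text{on }[\phi_-,\phi_+].
\end{equation}
It is affine in $v$ and invariant under rescaling of $\phi$. As the oscillation of $V$ becomes small compared with $V$, it reduces to the concavity of $\sqrt{|V-v|}$ on the intervals where $V\ne v$. The following is our main theorem.

\begin{theorem}\label{thm:main}
Assume (A), and suppose that the principal bounce exists. If \emph{(C$_v$)} holds for some $v\le v_*$, then every non-vacuum solution other than the principal bounce has level strictly greater than $v$.

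In particular, if \emph{(C$_{v_*}$)} holds, the principal bounce is the unique ground state.
\end{theorem}

We apply this to the tilted quartic potential
\begin{equation}\label{quartic}
V(\phi)=\Lambda+\lambda\Big(\frac{x^4}4-\frac{x^2}2+bx\Big),\qquad x=\frac\phi\eta .
\end{equation}
Here $\lambda,\eta>0$ and $0\le b<2/\sqrt{27}$, and $\Lambda$ is such that $V>0$. The lower well is $\phi_-$.

\begin{corollary}\label{cor:quartic}
Let $V$ be given by \eqref{quartic}. Set $v_1=\min\{\Lambda,\frac32V(\phi_-)\}$ and assume $V(\phi_+)<v_1$. Then the ground state exists, is unique and is $\mathrm O(4)$-symmetric in each of the following cases.
\begin{enumerate}
\item Some non-vacuum solution has level at most $v_1$.
\item $\eta\le\eta_0(\Lambda,\lambda,b)$.
\item $b=0$ and $\Lambda\le\frac32V(\phi_-)$, with $\eta$ arbitrary.
\end{enumerate}
In case (3) the ground state is the principal bounce if $\eta^2<3\lambda/(4\Lambda)$, and the Hawking--Moss solution otherwise.
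\end{corollary}

Case (1) puts no bound on the height of the barrier or on $\eta$. Case (3) is the counterpart, with gravity, of the uniqueness theorem for the Allen--Cahn ground state on the sphere \cite[Theorem 2.8]{CGGM}.

No concavity condition is needed when gravity is weak. Let $F$ satisfy (A), except that it need not be positive, and put
\[
V_\kappa(\phi)=3+\kappa F(\phi/\sqrt\kappa).
\]
Thus $\kappa$ is the gravitational coupling in units of the Hubble radius.

\begin{theorem}\label{thm:weak}
For every such $F$ there is $\kappa_0>0$ with the following property. If $0<\kappa<\kappa_0$, then \eqref{ES} with potential $V_\kappa$ has a ground state, and all its ground states are $\mathrm O(4)$-symmetric.
\end{theorem}

Finally, we settle the problem in the thin-wall model used in \cite{CDL}, at every coupling. Fix vacuum energies $V_+>0$ and $V_-\ge0$ and a tension $\sigma>0$. A \emph{thin-wall solution} is a closed connected $4$-manifold obtained by gluing two smooth compact Riemannian manifolds $M_\pm$ isometrically along their non-empty boundary $\Sigma$, such that
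\begin{equation}\label{israel}
\Ric=V_\pm\,g\ \text{ in }M_\pm,\qquad A_++A_-=\frac\sigma2\,g_\Sigma .
\end{equation}
Here $A_\pm$ are the second fundamental forms with respect to the outward normals. The action is $S=-V_+|M_+|-V_-|M_-|-\frac\sigma2|\Sigma|$.

\begin{theorem}\label{thm:thin}
There is a unique thin-wall solution of least action. It is the Coleman--De Luccia solution, in which $M_+$ and $M_-$ are geodesic balls in space forms.
\end{theorem}

\begin{remark*}
We do not prove the conjecture for arbitrary smooth potentials at arbitrary coupling. Condition (C$_v$) can fail even for \eqref{quartic}, for instance if $b>0$ and $v$ is close to $V(\phi_0)$. We also do not treat the decay of flat or anti-de Sitter space.
\end{remark*}

\noindent\textbf{Organization.} Section \ref{sec:ode} deals with symmetric solutions. We prove Theorem \ref{thm:gradient} in Section \ref{sec:grad}, Theorem \ref{thm:main} in Section \ref{sec:action} and Corollary \ref{cor:quartic} in Section \ref{sec:quartic}. Theorems \ref{thm:weak} and \ref{thm:thin} occupy Sections \ref{sec:weak} and \ref{sec:thin}.

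\subsection*{Notation} A dot denotes $d/dr$, and $|\cdot|$ applied to a manifold denotes its volume. We write $V_{\min}=\min V$ and
\[
X=|\nabla\phi|^2,\qquad Q(t,X)=\big(V(t)-X/2\big)\big(V(t)+X\big).
\]
For a pair $(\rho,U)$ we write
\[
w=\dot U,\qquad h=3\dot\rho/\rho,\qquad J=\rho^3w,\qquad P=V(U)-w^2/2 .
\]

\section{Symmetric solutions}\label{sec:ode}

For \eqref{warped}, system \eqref{ES} and regularity at $r=0$ amount to
\begin{equation}\label{ode}
\ddot U+h\dot U=V'(U),\qquad 3\ddot\rho=-(V(U)+w^2)\rho,
\end{equation}
with $(U,w,\rho,\dot\rho)(0)=(a,0,0,1)$. The contraction principle applies to the integral form
\begin{equation}\label{integral}
w(r)=\rho(r)^{-3}\int_0^r\rho^3V'(U),\qquad \dot\rho(r)=1-\frac13\int_0^r(V(U)+w^2)\rho .
\end{equation}
It gives a unique solution for each $a$, which depends smoothly on $a$ and is smooth at the pole. Differentiation shows that
\begin{equation}\label{first}
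\dot J=\rho^3V',\qquad \dot P=hw^2,\qquad \dot h=-\frac{h^2}3-V-w^2,\qquad \dot\rho^2+\frac{\rho^2P}3=1 .
\end{equation}

For $a\in(\phi_-,\phi_0)$, let $(0,L)$ be the maximal interval on which $\rho>0$, $w>0$ and $U<\phi_+$. On it $\rho$ is concave and $h$ is decreasing. By Sturm comparison, $L\le\pi\sqrt{3/V_{\min}}$. Hence $\rho$, $U$ and $J$ have finite limits at $L$.

\begin{lemma}\label{lem:types}
We have $U(L)>\phi_0$, and $a$ is of exactly one of the following types.
\begin{enumerate}
\item[(O)] Overshoot: $\rho(L)>0$, $U(L)=\phi_+$ and $w(L)>0$.
\item[(U)] Undershoot: $\rho(L)>0$, $U(L)<\phi_+$ and $w(L)=0$.
\item[(B)] $\rho(L)=0$, $U(L)<\phi_+$, and $(\rho,U)$ is a bounce.
\end{enumerate}
Types (O) and (U) are open conditions on $a$.
\end{lemma}

\begin{proof}
Suppose $\rho(L)>0$. Then $w=J/\rho^3$ stays bounded, so the solution extends past $L$. Thus $w(L)=0$ or $U(L)=\phi_+$, and uniqueness prevents both from holding.

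Suppose $\rho(L)=0$. If $J(L)>0$, then $\rho w\to\infty$, and \eqref{first} gives $\dot\rho^2\le1+\rho^2w^2/6\le\rho^2w^2$ near $L$. Then $\int w\ge\int|\dot\rho|/\rho=\infty$, which is impossible. So $J(L)=0$. As $\rho$ decreases near $L$, we get
\[
w(r)=-\rho(r)^{-3}\int_r^L\rho^3V'=O(L-r),
\]
and $\dot\rho(L)=-1$ by \eqref{first}. The reversed solution therefore satisfies \eqref{integral} with initial value $U(L)$. It is smooth at the pole, and $U(L)\ne\phi_+$ by uniqueness.

In cases (U) and (B) we have $J(L)=0$. Since $J$ increases while $U<\phi_0$, this forces $U(L)>\phi_0$. Openness follows from $\dot U(L)>0$ in case (O), and from $\dot w(L)=V'(U(L))<0$ in case (U).
\end{proof}

Let $X_a=(w\circ U^{-1})^2$. This is a positive continuous function of $(a,t)$ on the open set where $a<t<U(L)$.

\begin{lemma}\label{lem:start}
Every $a$ sufficiently close to $\phi_-$ is of type (O). As $a\downarrow\phi_-$, we have $X_a\to\infty$ locally uniformly on $(\phi_-,\phi_+)$.
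\end{lemma}

\begin{proof}
Fix $\delta>0$ small and $N$ large. As $a\downarrow\phi_-$, the solution converges away from the second pole to the round vacuum with $U\equiv\phi_-$. At that pole $h\to-\infty$. So for $a$ close to $\phi_-$, we have $h\le-N$ wherever $U\ge\phi_-+\delta$. Now
\[
\frac{dw}{dU}=\frac{V'}{w}-h .
\]
This is at least $N$ for $\phi_-+\delta\le U\le\phi_0$. If $N$ is large, it remains positive afterwards, because $w$ is then large. Hence $a$ is of type (O), and $w\ge N\delta$ wherever $U\ge\phi_-+2\delta$.
\end{proof}

Let $a_*\in(\phi_-,\phi_0]$ be the largest number such that every $a\in(\phi_-,a_*)$ is of type (O). If $a_*<\phi_0$, then $a_*$ is of type (B) by Lemma \ref{lem:types}. This will be the principal bounce.

\begin{lemma}\label{lem:identities}
A bounce of level $v$ satisfies $P\ge V_{\min}$, $v>\max V(\phi_\pm)$, and
\[
\int_0^LQ(U,w^2)\rho^3=12,\qquad \int_0^LV\rho^3=2\int_0^L\rho=\frac{12}v,\qquad\int_0^L(V+w^2)\rho=6 .
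\]
\end{lemma}

\begin{proof}
Since $\dot P=hw^2$, the function $P$ first increases and then decreases. It equals $V$ at the poles, so $P\ge V_{\min}$.

The function $y=\dot\rho$ decreases from $1$ to $-1$, which gives the last identity. The middle one follows from $(\rho^2y)^{\cdot}=2\rho-V\rho^3$ and $|S^3|=2\pi^2$. Put $\nu=3(1-y)^2(2+y)$. By \eqref{ode} and \eqref{first}, $\dot\nu=Q(U,w^2)\rho^3$, which gives the first identity. The same equations yield
\begin{equation}\label{positivity}
\frac d{dr}\Big(\frac\nu P\Big)=\Big(V+\frac{w^2}{(1+y)^2}\Big)\rho^3 .
\end{equation}
Integrating, we find $v>V(U(L))>V(\phi_+)$. Reversing $r$ gives $v>V(\phi_-)$.
\end{proof}

\section{The sharp gradient estimate}\label{sec:grad}

Let $(M,g,\phi)$ be a non-constant solution. The maximum principle and the identity $\int_MV'(\phi)=0$ give
\begin{equation}\label{range}
\phi_-<\min\phi<\phi_0<\max\phi<\phi_+ .
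\end{equation}
Given $a\in(\phi_-,\phi_0)$, define on $\Omega_a=\{a<\phi<U(L)\}$ the smooth functions
\[
r=U^{-1}\circ\phi,\qquad \zeta=1-|\nabla r|^2=1-\frac{X}{X_a(\phi)} .
\]

\begin{lemma}\label{lem:touch}
Suppose that $\zeta\ge0$ in $\Omega_a$.
\begin{enumerate}
\item On each component of $\Omega_a$, either $\zeta>0$, or $\zeta\equiv0$ and $\nabla^2r=\frac h3(g-dr\otimes dr)$.
\item If $\min\phi=a$, then every minimum point is non-degenerate, and $\zeta\equiv0$ in a punctured neighborhood of it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=\dot w/w$ and $s=|\nabla r|$, and evaluate all functions of the model at $r$. The equation for $\phi$ reads $w\Delta r+\dot ws^2=\dot w+hw$, that is,
\[
\Delta r=h+q\zeta .
\]
By the Einstein equation and \eqref{first},
\[
\Ric(\nabla r,\nabla r)=s^2(V+w^2s^2)=-s^2\Big(\dot h+\frac{h^2}3+w^2\zeta\Big).
\]
Bochner's formula therefore becomes
\begin{equation}\label{bochner}
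-\frac12\Delta\zeta=|\nabla^2r|^2-\frac{s^2h^2}3+q\langle\nabla r,\nabla\zeta\rangle+s^2(\dot q-w^2)\zeta .
\end{equation}
Where $s>0$, put $n=\nabla r/s$. Then $\nabla^2r(n,n)=-\langle\nabla r,\nabla\zeta\rangle/(2s^2)$, and
\[
|\nabla^2r|^2\ge\frac13\big(\Delta r-\nabla^2r(n,n)\big)^2\ge\frac{(\Delta r)^2}3+\frac{\Delta r}{3s^2}\langle\nabla r,\nabla\zeta\rangle .
\]
It follows that
\begin{equation}\label{super}
\mathcal M\zeta+c\,\zeta\le0,\qquad \mathcal M=\frac12\Delta+\Big(q+\frac{\Delta r}{3s^2}\Big)\langle\nabla r,\nabla\,\cdot\,\rangle,
\end{equation}
where $c=\frac13(h^2+2hq+q^2\zeta)+s^2(\dot q-w^2)$. By the strong maximum principle, the zero set of $\zeta$ is open. On it \eqref{bochner} gives $|\nabla^2r|^2=h^2/3$, while $\Delta r=h$ and $\nabla^2r(\nabla r,\cdot)=0$. This proves (1).

Now let $\phi(p)=a=\min\phi$. We have $X_a(t)=\frac12V'(a)(t-a)+o(t-a)$. The inequality $X\le X_a(\phi)$ thus implies that every eigenvalue of $\nabla^2\phi(p)$ is at most $V'(a)/4$. The four eigenvalues add up to $V'(a)>0$, so they all equal $V'(a)/4$. Hence $p$ is non-degenerate and $\zeta\to0$ at $p$.

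As $r\to0$ we have $rh\to3$, $rq\to1$ and $r^2\dot q\to-1$. On a small punctured ball $B\setminus\{p\}$ it follows that $c>0$ and $\mathcal M(1/r)<0$. For $\e>0$, the function $\zeta+\e/r$ is then a strict supersolution of $\mathcal M$ which tends to $+\infty$ at $p$. Its minimum is attained on $\partial B$. Letting $\e\to0$ gives $\zeta\ge\min_{\partial B}\zeta$ in $B\setminus\{p\}$. Since $\zeta\to0$ at $p$, the function $\zeta$ vanishes somewhere on $\partial B$, and (1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gradient}]
We move the barrier $X_a$ from $a=\phi_-$ to $a=a_*$.

\begin{claim}
We have $a_*\le\min\phi$, and $X\le X_{a_*}(\phi)$ in $\Omega_{a_*}$.
\end{claim}

Let $a_1=\min\{a_*,\min\phi\}$. For $a\in(\phi_-,a_1)$ we have $\Omega_a=M$. Consider the set of such $a$ for which $\zeta>0$ on $M$. It is open, and it is non-empty by Lemma \ref{lem:start}. It is closed in $(\phi_-,a_1)$ by Lemma \ref{lem:touch}(1), because $\zeta=1$ at a maximum point of $\phi$. So it is the whole interval, and in the limit $X\le X_{a_1}(\phi)$ in $\Omega_{a_1}$.

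Suppose that $a_1=\min\phi<a_*$. Then $a_1$ is of type (O). By Lemma \ref{lem:touch}, $\Omega_{a_1}$ is the complement of a finite set and $\zeta$ vanishes identically there. This again fails at a maximum point of $\phi$, and the claim follows.

By \eqref{range} we now know that $a_*<\phi_0$. Let $(\rho,U)$ be the bounce with $U(0)=a_*$. It does not depend on $(M,g,\phi)$.

\begin{claim}
We have $\max\phi\le U(L)$.
\end{claim}

At a point where $\phi=U(L)$ we have $\Delta\phi<0$. Such a point is not a local minimum, so it lies in the closure of $\Omega_{a_*}$, and therefore $\nabla\phi=0$ there. If the set $\{\phi>U(L)\}$ were non-empty, $\phi$ would be superharmonic in it. Hopf's lemma, applied in a small interior ball touching its boundary, would give a contradiction. This proves the claim, and with it \eqref{grad}.

It remains to discuss equality. Lemma \ref{lem:touch}(2) applies at both poles, the second after reversing $r$ and the sign of $\phi$. Hence $\Omega_{a_*}$ is the complement of a finite set, and any equality in \eqref{grad} forces $\zeta\equiv0$ there. Then $\phi$ has no critical points in $\Omega_{a_*}$, so it attains the values $U(0)$ and $U(L)$. The flow of $\nabla r$ identifies $\Omega_{a_*}$ with $(0,L)\times\Gamma$, where $\Gamma$ is connected. Lemma \ref{lem:touch}(1) gives $g=dr^2+\rho^2g_\Gamma$. Since $r$ is the distance from the unique minimum point of $\phi$ and $\dot\rho(0)=1$, the manifold $(\Gamma,g_\Gamma)$ is the unit sphere.
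\end{proof}

\section{The action inequality}\label{sec:action}

We recall the following result.

\begin{theorem}[Gursky \cite{Gursky}]\label{thm:gursky}
A closed connected Riemannian $4$-manifold with nonnegative Yamabe constant satisfies $\int_M\frac14(R^2-3|\Ric|^2)\le24\pi^2$.
\end{theorem}

Indeed, the integral is conformally invariant and the integrand is at most $R^2/16$. One evaluates it on a Yamabe minimizer and uses Aubin's upper bound for the Yamabe constant.

For a solution of \eqref{ES}, the eigenvalues of $\Ric$ are $V,V,V,V+X$. Thus $R>0$, and
\begin{equation}\label{gursky}
\int_MQ(\phi,X)\le24\pi^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(\rho,U)$ be the principal bounce. Write $X_*=X_{a_*}$ and $r_0=U^{-1}(\phi_0)$, and set
\[
\ell(t,X)=Q(t,X)-vV(t)=V(V-v)+\frac{VX}2-\frac{X^2}2 .
\]
We will show that $\int_M\ell(\phi,X)\ge0$, by adding a divergence which makes the integrand vanish on the bounce. Define $\psi_-$ on $[U(0),\phi_0]$ and $\psi_+$ on $[\phi_0,U(L)]$ by
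\[
\psi_-(U(r))=-\frac1{J(r)}\int_0^r\ell(U,w^2)\rho^3,\qquad
\psi_+(U(r))=\frac1{J(r)}\int_r^L\ell(U,w^2)\rho^3 .
\]
The right-hand sides are smooth radial functions near the respective poles, where $U$ has non-degenerate critical points. So $\psi_\pm$ are smooth up to the endpoints. They satisfy
\begin{equation}\label{psi}
\ell(t,X_*)+\psi_\pm'X_*+\psi_\pm V'=0 .
\end{equation}
By Lemma \ref{lem:identities}, their jump at $\phi_0$ is
\[
j:=\psi_+(\phi_0)-\psi_-(\phi_0)=\frac{12}{J(r_0)}\Big(1-\frac v{v_*}\Big)\ge0 .
\]
Put $\mu=V(V-v)+\psi_\pm V'$, with the sign determined by the side of $\phi_0$.

\begin{claim}\label{cl:mu}
We have $\mu\ge0$ and $v<V(\phi_0)$.
\end{claim}

For $r\ne r_0$, the identity $\dot J=\rho^3V'$ gives
\begin{align*}
\frac d{dr}\Big(\frac{J\mu}{V'}\Big)
&=\rho^3\Big[V(V-v)+w^2\Big(\frac{V(V-v)}{V'}\Big)'-\ell(U,w^2)\Big]\\
&=\rho^3w^2\Big[\frac32V-v+\frac{V(v-V)V''}{V'^2}+\frac{w^2}2\Big].
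\end{align*}
This is positive by (C$_v$). The function $J\mu/V'$ vanishes at both poles, so it is positive on $(0,r_0)$ and negative on $(r_0,L)$. The same is true of $V'$, and hence $\mu\ge0$.

Condition (C$_v$) at $\phi_0$ gives $v\le V(\phi_0)$. If equality held, $V(V-v)/V'$ would tend to zero at $\phi_0$. The monotonicity above would then give $\psi_-(\phi_0)>0>\psi_+(\phi_0)$, contradicting $j\ge0$. This proves the claim.

In particular, solutions with $\phi\equiv\phi_0$ have level greater than $v$. Let $(M,g,\phi)$ be a non-constant solution other than the principal bounce. By Theorem \ref{thm:gradient}, we have $U(0)<\phi<U(L)$ and $X<X_*(\phi)$.

\begin{claim}
We have
\begin{equation}\label{identity}
\int_M\ell(\phi,X)=\int_M(X_*-X)\Big(\frac\mu{X_*}+\frac X2\Big)+j\int_{\{\phi>\phi_0\}}|V'| .
\end{equation}
\end{claim}

Let $\psi$ equal $\psi_-$ to the left of $\phi_0$ and $\psi_+-j$ to the right. It is Lipschitz, and testing $\Delta\phi=V'(\phi)$ with $\psi(\phi)$ gives $\int_M(\psi'X+\psi V')=0$. Therefore
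\[
\int_M\ell(\phi,X)=\int_M\big(\ell(\phi,X)+\psi_\pm'X+\psi_\pm V'\big)+j\int_{\{\phi>\phi_0\}}|V'| .
\]
The first integrand on the right is a quadratic polynomial in $X$ with leading coefficient $-\frac12$. It equals $\mu$ at $X=0$, and it vanishes at $X=X_*$ by \eqref{psi}. Factoring it proves the claim.

By Claim \ref{cl:mu}, the right-hand side of \eqref{identity} is strictly positive. Together with \eqref{gursky}, this gives
\[
v\int_MV(\phi)<\int_MQ(\phi,X)\le24\pi^2 .\qedhere
\]
\end{proof}

\section{The case of the quartic potential}\label{sec:quartic}

\begin{lemma}\label{lem:quartic}
The potential \eqref{quartic} satisfies \emph{(C$_v$)} whenever $V(\phi_+)\le v\le v_1$.
\end{lemma}

\begin{proof}
By scaling we may take $\eta=\lambda=1$, so that $V=\Lambda+F$ with $F=x^4/4-x^2/2+bx$. Put $\tau=v-V$ and $d=F'^2+2\tau F''$. Condition (C$_v$) reads
\begin{equation}\label{goal}
Vd-2\tau F'^2\ge0 .
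\end{equation}

\noindent\textbf{Case 1: $\tau\le0$.} It suffices to show $d\ge0$, which is clear where $F''\le0$. Elsewhere $x^2>1/3$, and $d'=2\tau F'''=12\tau x$. Thus $d$ decreases as $|x|$ increases, until $\tau$ vanishes. This happens before we pass the adjacent well, since $v\ge V(\phi_\pm)$. At that point $d=F'^2\ge0$.

\smallskip
\noindent\textbf{Case 2: $\tau>0$ and $F''\ge0$.} Both terms in (C$_v$) are nonnegative, since $v\le\frac32V_{\min}$.

\smallskip
\noindent\textbf{Case 3: $\tau>0$ and $F''<0$.} Here $z=x^2<1/3$, and $\tau\le-F$ because $v\le\Lambda$. Hence
\[
d\ge d_0:=F'^2-2FF''=(b-2x^3)^2+\tfrac32z^2(1-3z)\ge0 .
\]
Let $\delta=V-V_{\min}$. Then $\delta\ge F(x)-F(-1)\ge(1-z)^2/4$. The inequality $v\le\frac32V_{\min}$ is equivalent to $V\ge3\delta+2\tau$. So the left side of \eqref{goal} is at least
\[
3\delta d+4\tau^2F''\ge3\delta d_0-4(1-3z)F^2 .
\]
Since $F=x(b-2x^3)-\frac z2(1-\frac92z)$, the Cauchy--Schwarz inequality gives
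\[
4(1-3z)F^2\le\Big(4z(1-3z)+\tfrac23\big(1-\tfrac92z\big)^2\Big)d_0=\big(\tfrac23-2z+\tfrac32z^2\big)d_0 .
\]
For $0\le z\le1/3$, the last expression is at most $\frac34(1-z)^2d_0\le3\delta d_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quartic}]
If there is no non-constant solution, the Hawking--Moss solution is the unique ground state. So assume that the principal bounce exists. We know that $v_*>V(\phi_+)$. By Lemma \ref{lem:quartic} and Theorem \ref{thm:main}, it suffices to prove $v_*\le v_1$.

If $v_*>v_1$, then Theorem \ref{thm:main} with $v=v_1$ shows that all non-vacuum solutions have level greater than $v_1$. This settles case (1). It also settles case (3), where the Hawking--Moss solution has level $\Lambda=v_1$.

For case (2), fix $v'\in(V(\phi_+),v_1)$. The constants below do not depend on $\eta$. On $\{V\ge v'\}\cap[\phi_-,\phi_+]$ we have $|V'(t)|\ge C^{-1}\eta^{-2}|t-\phi_0|$. Let $I$ be one of the two intervals on which $V(U)>v'$ and $U\ne\phi_0$. There $f=|U-\phi_0|$ is positive and satisfies
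\[
-\rho^{-3}(\rho^3\dot f)^{\cdot}\ge C^{-1}\eta^{-2}f .
\]
So the first Dirichlet eigenvalue of $I$ with weight $\rho^3$ is at least $C^{-1}\eta^{-2}$. By concavity, $\rho\ge\frac14\sup_I\rho$ on the middle half of $I$, and a tent function bounds this eigenvalue by $C|I|^{-2}$. Hence $|I|\le C\eta$. Since $P\ge V_{\min}$, we also have $\int w^2\,dr=\int w\,dU\le C\eta$. Lemma \ref{lem:identities} now gives
\[
6=\int_0^L(V+w^2)\rho\le\frac{6v'}{v_*}+C\eta,
\]
where we used $\rho^2\le3/V_{\min}$. Thus $v_*\le v_1$ for small $\eta$.

We finish by checking the threshold in case (3), which is the familiar one from \cite{JS}. Suppose $\eta^2\ge3\lambda/(4\Lambda)$. For $x^2\le1/3$ we have $V''\ge-\frac43\Lambda(1-3x^2)$, and $V\ge\Lambda(1-2x^2)$ because $\lambda<4\Lambda$. So $\frac34V''+V\ge0$ on $\R$. Bochner's formula and $\int(\Delta\phi)^2=-\int V''X$ give
\[
0\ge\int_M\big(\tfrac34V''+V+X\big)X,
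\]
and $\phi$ is constant.

Suppose instead that $\eta^2<3\lambda/(4\Lambda)$. As $a\uparrow0$, the function $U/a$ converges to the regular solution of $\ddot f+h\dot f=V''(0)f$ on the Hawking--Moss sphere. The number $-V''(0)$ exceeds the first nonzero eigenvalue $\frac43\Lambda$ of that sphere. Sturm comparison of $\dot f$ with $\rho$ shows that $\dot f$ changes sign before the second pole. So $a$ is of type (U) when it is close to $0$. Hence $a_*<0$, and a bounce exists.
\end{proof}

\section{Arbitrary double wells in weak gravity}\label{sec:weak}

In terms of $u=\phi/\sqrt\kappa$, system \eqref{ES} with potential $V_\kappa$ becomes
\begin{equation}\label{ESk}
\Ric-3g=\kappa\big(du\otimes du+F(u)g\big),\qquad\Delta u=F'(u).
\end{equation}
Let $u_-<u_0<u_+$ be the critical points of $F$. All solutions take values in $[u_-,u_+]$, so we may assume that $F'$ is constant near $+\infty$ and near $-\infty$. On the unit sphere $(S^4,g_0)$, let
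\[
E(u)=\int_{S^4}\frac{|\nabla u|^2}2+F(u).
\]
We use the following facts from \cite[Theorems 2.1, 2.3 and 2.7]{CGGM}.
\begin{itemize}
\item The least energy $E_0$ among critical points of $E$ other than $u_\pm$ is attained.
\item It equals the mountain pass level between $u_-$ and $u_+$, and $E_0>E(u_\pm)$.
\item Every critical point attaining it has Morse index one, and is radial and monotone about some axis.
\end{itemize}
The optimal path in \cite{CGGM} is built from first eigenfunctions and the heat flow, both of which respect radial symmetry. So $E_0$ is also the mountain pass level among radial functions.

\begin{lemma}\label{lem:exist}
For small $\kappa$, there is an $\mathrm O(4)$-symmetric non-vacuum solution of \eqref{ESk} with action $-8\pi^2+\kappa E_0+O(\kappa^2)$.
\end{lemma}

\begin{proof}
We write \eqref{ode} as a variational problem on the unit sphere, in the variable $\vartheta=\arccos\dot\rho$. For $(V,\xi)$ near $(3,0)$, define $w$ near $0$, and then $\mathcal L(V,\xi)$, by
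\[
\xi=\frac{w\sqrt{3P}}{V+w^2},\qquad \mathcal L=-\frac{9V}{P(V+w^2)},\qquad\text{where }P=V-\frac{w^2}2 .
\]
A computation gives
\[
d\mathcal L=(3/P)^{3/2}w\,d\xi+\frac{9\,dV}{P(V+w^2)} .
\]
Let $U(\vartheta)$ be a smooth radial critical point of $\int_{S^4}\mathcal L(V(U),|\nabla U|)$. Take $\xi=dU/d\vartheta$ and set
\[
\rho=\sqrt{3/P}\,\sin\vartheta,\qquad dr=\frac{\sqrt{3P}}{V+w^2}\,d\vartheta .
\]
Then $\dot U=w$, and the Euler--Lagrange equation is $(\rho^3w)^{\cdot}=\rho^3V'$. Hence $\dot P=hw^2$. Differentiating the definition of $\rho$, we obtain $\dot\rho=\cos\vartheta$, and then $3\ddot\rho=-(V+w^2)\rho$. So $(\rho,U)$ is a solution of \eqref{ES}. Its action is $-2\pi^2\int V\rho^3\,dr=\int_{S^4}\mathcal L$.

For $V=V_\kappa$ and $U=\sqrt\kappa\,u$, we have
\[
\mathcal L=-3+\kappa\Big(\frac{|\nabla u|^2}2+F(u)\Big)+\kappa^2\mathcal R_\kappa(u,|\nabla u|^2).
\]
On any compact set, $\mathcal R_\kappa$ and its derivatives stay bounded as $\kappa\to0$. Choose a compactly supported smooth cutoff $\chi(u,|\nabla u|^2)$ equal to $1$ where $|u|+|\nabla u|\le K$. Consider $E+\kappa\int\chi\mathcal R_\kappa$ on radial $W^{1,2}$ functions. For small $\kappa$ it is coercive and its integrand is uniformly convex in $\nabla u$, so it satisfies the Palais--Smale condition. It differs from $E$ by $O(\kappa)$. The mountain pass theorem gives a critical point $u$ at level $E_0+O(\kappa)$, which is therefore different from $u_\pm$.

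Integrating its equation from the nearest pole gives $|\nabla u|\le\frac\pi2\sup|F'|+O(\kappa)$. The energy bound then controls $|u|$. Thus, if $K$ is chosen large and then $\kappa$ small, the cutoff equals $1$ near the values of $(u,|\nabla u|^2)$. By elliptic regularity $u$ is smooth, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\kappa_i\to0$, and let $(M_i,g_i,u_i)$ be non-vacuum solutions of \eqref{ESk} with action at most $-8\pi^2+\kappa_i(E_0+o(1))$. Then they are $\mathrm O(4)$-symmetric for large $i$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. By Theorem \ref{thm:gradient} and Lemma \ref{lem:identities}, $|\nabla u_i|^2\le2(F(u_i)-\min F)$. So $\Ric_{g_i}-3g_i\to0$ uniformly, and the action bound gives $\liminf|M_i|\ge|S^4|$. By Anderson's volume pinching theorem \cite{Anderson}, a sequence with these two properties converges to $(S^4,g_0)$ in $C^{1,\alpha}$, up to diffeomorphisms. System \eqref{ESk} is elliptic in harmonic coordinates. We may therefore assume that $(g_i,u_i)\to(g_0,u)$ smoothly.

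The limit $u$ is a critical point of $E$. It takes the value $u_0$, so it is different from $u_\pm$. Since
\[
Q=3V+3\kappa_i\Big(\frac{|\nabla u_i|^2}2+F(u_i)\Big)+O(\kappa_i^2),
\]
inequality \eqref{gursky} bounds the action below by $-8\pi^2+\kappa_i(E(u)+o(1))$. Hence $E(u)=E_0$. So $u$ has index one, and is radial and monotone.

By the slice theorem \cite{Ebin}, we may arrange that $\Div_{g_0}g_i=0$. Let $\mathcal K$ be the kernel of $\Delta-F''(u)$.

\begin{claim}
After rotations, $Yu_i\perp\mathcal K$ in $L^2(g_0)$ for every Killing field $Y$ of $g_0$ which vanishes at the poles.
\end{claim}

If $u$ is constant, the index bound shows that $\mathcal K$ is trivial or consists of the linear functions. We rotate so that the projection of $u_i$ to $\mathcal K$ is radial, and the claim follows.

If $u$ is not constant, decompose $\mathcal K$ into spherical harmonics on $S^3$. In degree one it contains the functions $Zu$, where $Z$ is a Killing field. Their radial factor $du/d\vartheta$ does not change sign, so zero is the lowest eigenvalue in degree one. Thus the functions $Zu$ span the degree one part of $\mathcal K$, and $\mathcal K$ has no part of higher degree. Rotate $(g_i,u_i)$ so as to minimize $\|u_i-u\|_{L^2}$. Then $u_i\perp Zu$ for every $Z$. For $f\in\mathcal K$, the function $Yf$ has the form $Zu$, so $\int f\,Yu_i=-\int u_i\,Yf=0$. This proves the claim.

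Let $\mathcal A_i$ be the linearization of \eqref{ESk} at $(g_i,u_i)$. These operators converge, as maps from $W^{2,2}$ to $L^2$, to the linearization $\mathcal A$ at $(g_0,u)$ with $\kappa=0$. If $\Div_{g_0}\gamma=0$, the first component of $\mathcal A(\gamma,f)$ is
\[
\tfrac12\big(\nabla^*\nabla\gamma+2\gamma-2(\tr\gamma)g_0-\nabla^2\tr\gamma\big).
\]
Its trace is $-(\Delta+3)\tr\gamma$, and $\Delta+3$ is invertible on $S^4$. So this component controls $\tr\gamma$, and then $\gamma$, in $W^{2,2}$. The second component is $\Delta f-F''(u)f$ plus terms in $\gamma$. Consequently
\[
\|(\gamma,f)\|_{W^{2,2}}\le C\|\mathcal A(\gamma,f)\|_{L^2}\qquad\text{if }\Div_{g_0}\gamma=0\text{ and }f\perp\mathcal K .
\]
The same estimate holds for $\mathcal A_i$ when $i$ is large, with $2C$ in place of $C$.

For $Y$ as in the claim, the Lie derivative of $(g_i,u_i)$ along $Y$ satisfies both constraints. It lies in the kernel of $\mathcal A_i$ by diffeomorphism invariance, so it vanishes. Hence $(g_i,u_i)$ is $\mathrm{SO}(4)$-invariant. It is therefore of the form \eqref{warped}, and so $\mathrm O(4)$-invariant.
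\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
By Lemma \ref{lem:rigid}, for small $\kappa$ every non-vacuum solution whose action does not exceed that of the solution in Lemma \ref{lem:exist} is $\mathrm O(4)$-symmetric. For fixed $\kappa$, these solutions form a non-empty compact set. Indeed, they solve \eqref{ode} with $U$ and $w$ uniformly bounded, and each takes the value $\phi_0$. So the least action is attained.
\end{proof}

\section{The thin-wall model}\label{sec:thin}

Consider a thin-wall solution and put $k_\pm=\frac13\tr A_\pm$. By \eqref{israel}, the trace-free parts of $A_+$ and $A_-$ are opposite. Comparing the Gauss equations on the two sides of $\Sigma$, we find
\[
k_++k_-=\frac\sigma2,\qquad \frac{V_+}3+k_+^2=\frac{V_-}3+k_-^2=:\frac1{\varrho^2}.
\]
So $k_\pm$ and $\varrho$ are constants determined by $V_\pm$ and $\sigma$. If $V_-=0$, then $k_->0$.

Let $B_\pm$ be the geodesic ball in the simply connected space form with $\Ric=V_\pm g$ whose boundary has principal curvatures $k_\pm$. Both boundaries are round spheres of radius $\varrho$. Gluing the two balls gives the Coleman--De Luccia solution, whose action we write as $-24\pi^2/v$. With $y_\pm=\varrho k_\pm$, the formula for the volume of a spherical cap gives
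\begin{equation}\label{caps}
\begin{aligned}
V_\pm^2|B_\pm|+(3V_\pm k_\pm+6k_\pm^3)|\partial B_\pm|&=12\pi^2,\\
V_\pm|B_\pm|+k_\pm|\partial B_\pm|&=\frac{4\pi^2\varrho^2}{1+y_\pm}.
\end{aligned}
\end{equation}
These also hold for a flat ball. Since $V_\pm\varrho^2=3(1-y_\pm^2)$ and $y_++y_->0$, the second identity implies
\begin{equation}\label{vbig}
\frac{V_\pm}v=\frac{1-y_\pm^2}2\Big(\frac1{1+y_+}+\frac1{1+y_-}\Big)<1 .
\end{equation}

\begin{lemma}\label{lem:thin}
Every thin-wall solution satisfies
\[
\mathcal Q:=\sum_\pm\Big(V_\pm^2|M_\pm|+(3V_\pm k_\pm+6k_\pm^3)|\Sigma|\Big)\le24\pi^2 .
\]
\end{lemma}

\begin{proof}
On $M_\pm$, choose a smooth function $\omega$ which vanishes on $\Sigma$ and has outward normal derivative $-k_\pm$. Let $\hat g=e^{2\omega}g$. The two second fundamental forms of $\Sigma$ for $\hat g$ are opposite. So $\hat g$ is $C^{1,1}$ across $\Sigma$ in its Fermi coordinates. Its Yamabe constant is positive, because
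\[
\int\big(6|\nabla f|_{\hat g}^2+\hat Rf^2\big)\,d\mathrm{vol}_{\hat g}
=\int\big(6|\nabla(e^\omega f)|^2+R\,(e^\omega f)^2\big)\,d\mathrm{vol}_g+3\sigma\int_\Sigma f^2 .
\]
Approximating $\hat g$ by smooth metrics in $W^{2,p}$ with $p>4$, we see that Theorem \ref{thm:gursky} holds for $\hat g$.

The quantity $Q_g=\frac14(R^2-3|\Ric|^2)$ obeys the transformation law
\[
e^{4\omega}Q_{\hat g}=Q_g+3\Div\Big(\big(\Ric-\tfrac R2g+\Delta\omega\,g-\nabla^2\omega+|\nabla\omega|^2g\big)\nabla\omega\Big).
\]
On $M_\pm$ we have $Q_g=V_\pm^2$. The last term has outward flux $3(V_\pm k_\pm+3k_\pm^3-k_\pm^3)$ per unit area of $\Sigma$. So the total integral of $Q_{\hat g}$ equals $\mathcal Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Let $\theta=|\Sigma|/(2\pi^2\varrho^3)$. Every component of $M_\pm$ meets $\Sigma$, so the Heintze--Karcher comparison theorem \cite{HK} gives $|M_\pm|\le\theta|B_\pm|$. By \eqref{caps}, the quantity $\mathcal Q+vS$ vanishes for the Coleman--De Luccia solution. Subtracting $\theta$ times this identity cancels the terms on $\Sigma$, and leaves
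\[
\mathcal Q+vS=\sum_\pm V_\pm(v-V_\pm)\big(\theta|B_\pm|-|M_\pm|\big).
\]
This is nonnegative by \eqref{vbig}. Lemma \ref{lem:thin} now gives $S\ge-24\pi^2/v$.

Suppose that equality holds. Then $|M_\pm|=\theta|B_\pm|$ whenever $V_\pm>0$. Hence $S=-24\pi^2\theta/v$, and so $\theta=1$. Equality in the comparison theorem means that the inward parallel hypersurfaces are umbilic and collapse at the same distance as in the model. Therefore $M_+=B_+$, and likewise $M_-=B_-$ if $V_->0$.

If $V_-=0$, we still know that $\Sigma$ is a round sphere of radius $\varrho$ with $A_-=g_\Sigma/\varrho$. Glue $M_-$ to $\R^4\setminus B_-$. The resulting metric is $C^{1,1}$ and Ricci-flat, hence smooth in harmonic coordinates, and it is Euclidean outside a compact set. By the Bishop--Gromov theorem it is the flat metric of $\R^4$. Thus $M_-=B_-$.
\end{proof}

\end{document}
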